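# Noetherian Artin–Schelter regular algebras are domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Artin, Tate and Van den Bergh conjectured that Artin–Schelter regular algebras are domains, and proved this for noetherian algebras of dimension at most four. We prove it for noetherian algebras of every dimension, over every field, and show that these algebras are maximal orders. The same holds for complete local algebras. More generally, every noetherian twisted Calabi–Yau algebra is a finite product of prime rings. For each prime ideal of such an algebra we prove a dimension formula for the homological transcendence degree of Yekutieli and Zhang. An example shows that the domain theorem fails if no finiteness condition is imposed.

## 1. Introduction

Throughout, $k$ is a field, algebras and bimodules are central over $k$, and $\otimes=\otimes_k$. We write $A^\circ$ for the opposite algebra and $A^e=A\otimes A^\circ$. *Noetherian* means left and right noetherian.

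A connected graded algebra $A$ is *Artin–Schelter (AS) regular of dimension $n$* if it has global dimension $n$ and
$$\dim_k\operatorname{Ext}^i_A(k,A)=\dim_k\operatorname{Ext}^i_{A^\circ}(k,A)=\delta_{in}.$$
As in [YZ2], we impose no growth condition. In the noetherian case polynomial growth is automatic [StZ]. We use the same definition for *complete local* algebras, meaning local algebras $(A,\mathfrak m)$ with $A/\mathfrak m=k$ and $A=\varprojlim A/\mathfrak m^j$.

An algebra $A$ is *twisted Calabi–Yau of dimension $n$* if it has a finite resolution by finitely generated projective $A^e$-modules, and $\operatorname{Ext}^i_{A^e}(A,A^e)$ is zero for $i\ne n$ and is an invertible bimodule $U$ for $i=n$. It is *Calabi–Yau* if $U\cong A$. Connected graded AS regular algebras are twisted Calabi–Yau [YZ2, Lemma 4.3 and Propositions 4.4, 4.5].

### The problem and previous results

Yekutieli and Zhang defined the homological transcendence degree of a simple artinian algebra $Q$ to be $\operatorname{Htr}Q=\operatorname{injdim}Q^e$. They proved that $\operatorname{Htr}Q(A)=\operatorname{gldim}A$ when $A$ is an AS regular *Ore domain* [YZ2, Theorem 0.2]. That hypothesis reflects a basic gap in noncommutative projective geometry. It has not been known whether a noetherian regular algebra has a quotient division ring at all.

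Artin, Tate and Van den Bergh conjectured that regular algebras of polynomial growth are noetherian domains [ATV, p. 338]. For noetherian connected graded regular algebras, the domain property was known in these cases:

- in dimension at most four [ATV, §3];
- under the Auslander condition [Le];
- under a polynomial identity [SZ].

Stafford proved the maximal order property assuming both the Auslander and the Cohen–Macaulay conditions [St].

Noetherian local rings of finite global dimension are known to be domains if they are semiprime [Wa], have dimension at most three [Ra, Sn], or are fully bounded [Te]. Reyes and Rogalski [RR] survey the problem. They also predict that indecomposable graded twisted Calabi–Yau algebras are prime, and prove this for a large class in dimension two.

### New results

**Theorem A.** *Every noetherian AS regular algebra, connected graded or complete local, is a domain and a maximal order in its quotient division ring.*

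**Theorem B.** *Every noetherian twisted Calabi–Yau algebra is a finite direct product of prime rings. If it is Calabi–Yau, the factors are maximal orders.*

Theorem B proves the prediction of Reyes and Rogalski for noetherian algebras, graded or not. It also applies to noetherian AS regular Hopf algebras with bijective antipode, since these are twisted Calabi–Yau [BZ].

For a prime ideal $P$, let $Q_P$ be the Goldie quotient ring of $A/P$. The next result is a noncommutative form of the equality $\operatorname{trdeg}k(P)+\operatorname{ht}P=\dim A$.

**Theorem C.** *Let $A$ be a noetherian twisted Calabi–Yau algebra of dimension $n$, and let $P$ be any prime ideal. The left and right flat dimensions of $Q_P$ over $A$ agree, and*
$$\operatorname{Htr}Q_P+\operatorname{fd}_A Q_P=n .$$
*Moreover, $Q_P$ is rigid and homologically uniform in the sense of [YZ2].*

For noetherian algebras, [YZ2, Theorem 0.2] is the graded case with $P=0$. Unlike [YZ2, Theorem 0.3(b,c)], Theorem C requires no Auslander or Gorenstein condition on $A/P$, and it does not require any tensor product to be noetherian.

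**Theorem D.** *Over every field there is a Koszul AS regular algebra of dimension three that is not a domain.*

This algebra has exponential growth. No such example exists in dimension two [Zh].

We do not prove that polynomial growth implies the noetherian property. Theorem A shows that this is all that remains of the conjecture stated above.

### Method

In commutative algebra one localizes $A$ at an associated prime $P$ and applies the Auslander–Buchsbaum formula. A noncommutative ring usually cannot be localized at $P$, so we localize only $A/P$. The complex $\operatorname{RHom}_A(A/P,A)$ then becomes concentrated in one degree. For graded algebras this is the "hammerhead" phenomenon of [YZ2, §4], which rests on [YZ1].

The main new observation is that this degree is the flat dimension of $Q_P$ over $A$. If $P$ is an associated prime of $A$, then $Q_P$ is therefore flat. This forces the prime radical to vanish.

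## 2. Duality pairs

A bimodule is *finite* if it is finitely generated on each side.

**Definition 2.1.** A *duality pair* $(A,\omega)$ consists of a noetherian algebra $A$ of finite global dimension and an invertible bimodule $\omega$ with the following property. For every finite bimodule $M$ and every $i$, there is a bimodule isomorphism
$$\operatorname{Ext}^i_A(M,\omega)\cong\operatorname{Ext}^i_{A^\circ}(M,\omega).$$
We denote this bimodule by $E^i(M)$.

The definition is left–right symmetric. The first description shows that $E^i(M)$ is finitely generated on the right, and that for an ideal $I$,
$$MI=0\ \Longrightarrow\ I\,E^i(M)=0. \tag{1}$$
The second description gives the mirror statements. In particular, $E^i(A/I)$ is a finite $A/I$-bimodule.

The next two propositions use Van den Bergh's duality arguments [VdB1, VdB2]. See also [WZ] for local rings and [LT] for division rings. We include proofs of the forms we need.

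**Proposition 2.2.** *If $A$ is noetherian and twisted Calabi–Yau, then $(A,U^{-1})$ is a duality pair.*

*Proof.* Choose a resolution $F\to A$ of length $n$ by finitely generated projective bimodules. Let $D$ be a semisimple algebra and $X$ an $A\otimes D$-module. Then $F\otimes_AX$ is a projective resolution of $X$ over $A\otimes D$. Thus
$$\operatorname{gldim}(A\otimes D)\le n. \tag{2}$$
In particular, $A$ has finite global dimension.

Put $F^\vee=\operatorname{Hom}_{A^e}(F,A^e)$, a projective bimodule resolution of $U[-n]$. For a left module $L$ and a right module $N$, we have $\operatorname{Hom}_{A^e}(F,L\otimes N)\cong N\otimes_AF^\vee\otimes_AL$. Hence, naturally in $L$ and $N$,
$$\operatorname{Ext}^p_{A^e}(A,L\otimes N)\cong\operatorname{Tor}^A_{n-p}(N,U\otimes_AL). \tag{3}$$

Let $M$ be a finite bimodule, and let $Y\to J$ be an injective resolution of a bimodule $Y$. The double complex
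$$\operatorname{Hom}_{A^e}(F,\operatorname{Hom}_A(M,J))=\operatorname{Hom}_{A^e}(M\otimes_AF,J)$$
gives a spectral sequence, natural in $Y$,
$$\operatorname{Ext}^p_{A^e}(A,\operatorname{Ext}^q_A(M,Y))\Longrightarrow\operatorname{Ext}^{p+q}_{A^e}(M,Y).$$

Take $\omega=U^{-1}$ and $Y=\omega\otimes\omega$ with the outer actions. The inner actions make this a spectral sequence of bimodules. Since $A$ is noetherian,
$$\operatorname{Ext}^q_A(M,Y)=\operatorname{Ext}^q_A(M,\omega)\otimes\omega.$$
By (3), only $p=n$ contributes. We obtain bimodule isomorphisms
$$\operatorname{Ext}^{n+q}_{A^e}(M,\omega\otimes\omega)\cong\omega\otimes_AU\otimes_A\operatorname{Ext}^q_A(M,\omega)\cong\operatorname{Ext}^q_A(M,\omega).$$
By symmetry, the left side is also isomorphic to $\operatorname{Ext}^q_{A^\circ}(M,\omega)$. ∎

The following proposition is needed only for the local case of Theorem A.

**Proposition 2.3.** *A noetherian complete local AS regular algebra belongs to a duality pair.*

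*Proof.* Write $(-)^*$ for the $k$-dual. By induction on length, $\operatorname{Ext}^i_A(-,A)$ vanishes on finite-dimensional modules for $i\neq n$. By biduality, $\Phi=\operatorname{Ext}^n_A(-,A)^*$ is an autoequivalence of the category of finite-dimensional left modules.

The module $A/\mathfrak m^j$ is the projective cover of $k$ among modules of Loewy length at most $j$. So $\Phi(A/\mathfrak m^j)\cong A/\mathfrak m^j$. Choosing compatible generators, we see that the bimodule $\omega=\varprojlim\Phi(A/\mathfrak m^j)$ is free of rank one on the left.

Let $J$ be an injective resolution of $A$ over $A^e$. Let $\Gamma,\Gamma'\subseteq J$ be the subcomplexes of left and right $\mathfrak m$-torsion elements. The only cohomology of $\Gamma$ is
$$H^n(\Gamma)=\varinjlim\operatorname{Ext}^n_A(A/\mathfrak m^j,A),$$
which is a direct limit of finite-dimensional bimodules. Also $\Gamma^*\cong\omega[n]$.

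We claim that $\Gamma\otimes^{\mathrm L}_AX\to X$ is an isomorphism whenever $X$ is bounded with left $\mathfrak m$-torsion cohomology. By extensions and direct limits, it suffices to take $X=k$. We have
$$(\Gamma\otimes^{\mathrm L}_Ak)^*\cong\operatorname{RHom}_A(k,\omega[n])\cong k,$$
so we need only show that the map is nonzero on $H^0$. The map
$$\operatorname{RHom}_A(k,k)\cong\operatorname{RHom}_A(k,A)\otimes^{\mathrm L}_Ak\longrightarrow k$$
is onto on $H^0$ and factors through $\Gamma\otimes^{\mathrm L}_Ak$. This proves the claim.

Let $M$ be a finite bimodule. The cohomology modules of $\Gamma\otimes^{\mathrm L}_AM$ and $M\otimes^{\mathrm L}_A\Gamma'$ are direct limits of finite-dimensional bimodules, so they are $\mathfrak m$-torsion on both sides. The claim and its mirror image give isomorphisms in the derived category of bimodules
$$\Gamma\otimes^{\mathrm L}_AM\cong\Gamma\otimes^{\mathrm L}_AM\otimes^{\mathrm L}_A\Gamma'\cong M\otimes^{\mathrm L}_A\Gamma'. \tag{4}$$

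Taking $M=A$ gives $\Gamma\cong\Gamma'$, so $\omega$ is also free of rank one on the right. The bimodules $\omega/\mathfrak m\omega$ and $\omega/\omega\mathfrak m$ are one-dimensional, so $\mathfrak m\omega=\omega\mathfrak m$. Any element outside this subspace is a free generator on both sides. Thus $\omega$ is invertible. Dualizing (4) gives $\operatorname{RHom}_A(M,\omega)\cong\operatorname{RHom}_{A^\circ}(M,\omega)$. ∎

## 3. The codimension of a prime ideal

In Sections 3–5, $(A,\omega)$ is a duality pair. For a prime ideal $P$, write $B=A/P$ and $Q=Q_P$. A left $B$-module $V$ is *torsion* if $Q\otimes_BV=0$. We use the following consequences of Goldie's theorem, and their mirror images.

- **(G1)** Every $Q$-module is flat and injective over $B$. Every nonzero ideal of $B$ contains a regular element.
- **(G2)** A bimodule that is torsion as a left $B$-module and finitely generated on the right is killed on the left by a nonzero ideal of $B$. Indeed, one regular element kills all its right generators.
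- **(G3)** Let $V$ be a $(B,Q)$-bimodule of finite length over $Q$. Then $V\to Q\otimes_BV$ is onto, and its kernel is killed by a nonzero ideal of $B$.

For (G3), apply (G2) to the torsion submodule. On the torsion-free quotient, regular elements of $B$ act by injective $Q$-linear maps, which must be bijective.

**Theorem 3.1.** *There is a unique integer $c=c(P)$ such that $W=Q\otimes_BE^c(B)$ is nonzero. It is also the unique integer with $E^c(B)\otimes_BQ\ne0$. Moreover, $W$ is a $Q$-bimodule that is free of rank one on each side.*

*Proof.* Put $W^q=Q\otimes_BE^q(B)$. This is a $(Q,B)$-bimodule of finite length over $Q$.

For a finite $B$-bimodule $M$, consider the change of rings spectral sequence
$$\operatorname{Ext}^p_{B^\circ}(M,\operatorname{Ext}^q_{A^\circ}(B,\omega))\Longrightarrow\operatorname{Ext}^{p+q}_{A^\circ}(M,\omega).$$
The left action on $\omega$ makes it a spectral sequence of left $A$-modules. By (1), its terms and its abutment are killed by $P$. We may therefore apply the exact functor $Q\otimes_B-$. Since $M_B$ has a resolution by finitely generated free modules, we obtain
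$$\operatorname{Ext}^p_{B^\circ}(M,W^q)\Longrightarrow Q\otimes_BE^{p+q}(M). \tag{5}$$

*Step 1: each $W^q$ is a right $Q$-module.* By (G3), it suffices to show that $W^q$ has no right torsion. Suppose otherwise, and take the least $q$ for which the right torsion submodule $T$ is nonzero. Choose a nonzero ideal $I$ of $B$ with $TI=0$, and put $M=B/I$ in (5).

The term in position $(0,q)$ contains $T$. For $q'<q$, the module $W^{q'}$ is a right $Q$-module and hence is injective over $B^\circ$. So all differentials leaving $(0,q)$ vanish, and this term survives. But $I\,E^q(B/I)=0$ by (1), so the abutment is zero. This is a contradiction.

Step 1 and its mirror image give
$$W^q\cong Q\otimes_BE^q(B)\otimes_BQ\cong E^q(B)\otimes_BQ.$$
Now (5) collapses to an isomorphism
$$Q\otimes_BE^p(M)\cong\operatorname{Hom}_{Q^\circ}(M\otimes_BQ,W^p). \tag{6}$$

*Step 2: exactly one $W^q$ is nonzero.* Since ${}_AB$ is perfect and $\omega$ is invertible, there is a biduality spectral sequence of left $A$-modules with terms
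$$\operatorname{Ext}^p_{A^\circ}(\operatorname{Ext}^q_A(B,\omega),\omega)=E^p(E^q(B))$$
in position $(p,-q)$. It converges to $B$ in total degree zero, and to zero in other degrees. Its terms are killed by $P$, by (1). Localizing and using (6), we obtain
$$\operatorname{Hom}_{Q^\circ}(W^q,W^p)\Longrightarrow Q.$$

In particular, some $W^q$ is nonzero. Let $a$ and $b$ be the least and greatest such indices. The term in position $(a,-b)$ is nonzero because $Q$ is simple artinian. Incoming differentials start at terms with $p<a$, and outgoing differentials end at terms with $q>b$. So this term survives, which forces $a=b$. Call this integer $c$.

It follows that $\operatorname{End}_{Q^\circ}(W)\cong Q$ as left $Q$-modules. The injective ring map $Q\to\operatorname{End}_{Q^\circ}(W)$ is therefore bijective, by comparison of lengths. Hence $W_Q$ has the same length as $Q_Q$ and is free of rank one. The same holds on the left by symmetry. ∎

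Say that $P$ is *associated* to a left $A$-module $L$ if
$$\operatorname{Hom}_A(B,L)=\{x\in L:Px=0\}$$
is not a torsion $B$-module. In that case $P$ contains the annihilator of $L$, by (G1).

Every nonzero finite bimodule has an associated prime. Indeed, choose $P$ maximal among the left annihilators of nonzero sub-bimodules. Then $P$ is prime, and it is associated by (G2).

**Theorem 3.2.** *Let $c=c(P)$. For every left $A$-module $L$ and every integer $i$, there is an isomorphism of left $Q$-modules*
$$Q\otimes_B\operatorname{Ext}^i_A(B,\omega\otimes_AL)\cong\operatorname{Tor}^A_{c-i}(W,L). \tag{7}$$
*Consequently:*

*(a) $P$ is associated to $\omega\otimes_AL$ if and only if $\operatorname{Tor}^A_c(Q,L)\ne0$;*

*(b) $Q$ has flat dimension $c$ over $A$ on each side.*

*Proof.* Since ${}_AB$ is perfect, the natural morphism
$$\operatorname{RHom}_A(B,\omega)\otimes^{\mathrm L}_AL\longrightarrow\operatorname{RHom}_A(B,\omega\otimes_AL)$$
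is an isomorphism in the derived category of $B$-modules. By Theorem 3.1,
$$Q\otimes_B\operatorname{RHom}_A(B,\omega)\cong W[-c]$$
in the derived category of $(Q,A)$-bimodules. This gives (7).

As $W_A\cong Q_A$, the case $i=0$ is (a). The case $i<0$ shows that $\operatorname{Tor}^A_j(Q,-)=0$ for $j>c$. Applying (a) to $L=\omega^{-1}\otimes_AB$ shows that $\operatorname{Tor}_c^A(Q,-)\neq0$. This proves (b) on the right, and the left side follows by symmetry. ∎

## 4. Semiprimeness and zero divisors

**Theorem 4.1.** *The algebra $A$ is semiprime.*

*Proof.* Suppose that the prime radical $N$ is nonzero. Choose a prime $P$ associated to $\omega\otimes_AN$. Since $\omega\otimes_AN\subseteq\omega$, the module $E^0(B)$ is not torsion. Hence $c(P)=0$.

By Theorem 3.2(a), $Q\otimes_AN\ne0$. By Theorem 3.2(b), $Q$ is flat over $A$, so the map $Q\otimes_AN\to Q$ is injective. Its image is $QN$, which is zero because $N\subseteq P$. This is a contradiction. ∎

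Let $K$ be the semisimple quotient ring of $A$. It is flat over $A$, and it is the product of the rings $Q_P$ over the minimal primes $P$. By Theorem 3.2(b), minimal primes have $c(P)=0$. Every non-minimal prime contains a regular element of $A$.

Consider the following condition.

**(F)** Every finitely generated left $A$-module has a finite resolution by free modules of finite rank.

The algebras in Theorem A satisfy (F). In the local case, finitely generated projective modules are free.

In the graded case, homogenize a presentation matrix to write a given module as $\widetilde L/(t-1)\widetilde L$, where $\widetilde L$ is a finitely generated graded $A[t]$-module and $\deg t=1$. The algebra $A[t]$ is noetherian, connected graded and of finite global dimension. So $\widetilde L$ has a finite graded free resolution. Reduction modulo $t-1$ keeps it exact, because $t-1$ acts injectively on every graded module.

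The remaining step is the classical rank argument; compare [Wa].

**Corollary 4.2.** *If $A$ satisfies (F), then $A$ is a domain.*

*Proof.* Let $0\ne a\in A$. Tensoring a finite free resolution of $Aa$ with $K$ shows that the length of $Ka$ is an integer multiple of the length of $K$. Since $0\neq Ka\subseteq K$, we have $Ka=K$. So $a$ is a unit of $K$. ∎

With Propositions 2.2 and 2.3, this proves the domain assertion of Theorem A.

## 5. Codimension one

For an ideal $H$, define the ideal $\nu(H)$ by $\nu(H)\omega=\omega H$. Since $\omega$ is invertible, $\nu$ is an automorphism of the lattice of ideals that preserves products. For a left module $L$, the annihilator of $\omega\otimes_AL$ is $\nu(\operatorname{ann}L)$.

**Lemma 5.1.** *If $\operatorname{Tor}^A_{c(P)}(Q,B)\ne0$, then $\nu(P)=P$. In particular, $\nu$ fixes every minimal prime.*

*Proof.* By Theorem 3.2(a), $P$ is associated to $\omega\otimes_AB$. Hence $\nu(P)\subseteq P$. The chain $P\subseteq\nu^{-1}(P)\subseteq\nu^{-2}(P)\subseteq\cdots$ stabilizes, so equality holds. ∎

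**Lemma 5.2.** *Let $A'$ be an $A$-sub-bimodule of $K$ containing $A$. Let $P$ be a non-minimal prime associated to $\omega\otimes_A(A'/A)$. Then $c(P)=1$ and $A\cap PA'\ne P$.*

*Proof.* The prime $\nu^{-1}(P)$ is not minimal, so it contains a regular element and kills no nonzero submodule of $A'$. Therefore $\operatorname{Hom}_A(B,\omega\otimes_AA')=0$. The long exact sequence now embeds $\operatorname{Hom}_A(B,\omega\otimes_A(A'/A))$ in $E^1(B)$. So $E^1(B)$ is not torsion, and $c(P)=1$.

By Theorem 3.2(a),
$$\operatorname{Tor}^A_1(Q,A')=0,\qquad\operatorname{Tor}^A_1(Q,A'/A)\ne0.$$
Hence $Q\to Q\otimes_AA'$ is not injective. This map is obtained by applying the exact functor $Q\otimes_B-$ to $A/P\to A'/PA'$. So the latter map is not injective either. ∎

**Proposition 5.3.** *The algebra $A$ is a finite direct product of prime rings.*

*Proof.* We may assume that $A$ is not prime. Let $I$ be a minimal prime, and let $J$ be the intersection of the other minimal primes. By the Chinese remainder theorem, it suffices to show that $I+J=A$.

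Put $A'=A/I\times A/J\subseteq K$, so that $A'/A\cong A/(I+J)$. If this is nonzero, choose a prime $P$ associated to $\omega\otimes_A(A'/A)$. By Lemma 5.1,
$$P\supseteq\nu(I+J)=I+J.$$
So $P$ is not minimal. Also $PA'=P/I\times P/J$, whence $A\cap PA'=P$. This contradicts Lemma 5.2. ∎

**Proposition 5.4.** *Suppose that $A$ is prime and that $\nu(P)=P$ whenever $c(P)=1$. Then $A$ is a maximal order.*

*Proof.* By [MR, 5.1.4] and left–right symmetry, it suffices to prove that
$$O_r(H):=\{q\in K:Hq\subseteq H\}$$
equals $A$ for every nonzero ideal $H$. Suppose not, and choose $H\neq0$ maximal such that $A'=O_r(H)\ne A$.

Let $H'$ be an ideal with $H'A'\subseteq A$. Then $H+H'A'$ is an ideal of $A$ whose right order contains $A'$. By maximality, $H'\subseteq H$. Thus $H$ is the left annihilator of $A'/A$.

Next, $H$ is prime. Suppose that $H_1H_2\subseteq H$ for ideals with $H_1\supsetneq H$. Then $H_1H_2A'\subseteq H\subseteq H_1$. So $H_2A'\subseteq O_r(H_1)=A$, and therefore $H_2\subseteq H$.

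For a regular element $h\in H$ we have $A'\subseteq h^{-1}A$. Hence $\omega\otimes_A(A'/A)$ is finitely generated on the right. Its left annihilator is the nonzero prime $P=\nu(H)$, which is associated to it by (G2).

Lemma 5.2 gives $c(P)=1$, so $H=\nu^{-1}(P)=P$. But then $PA'=P$, contrary to Lemma 5.2. ∎

**Proof of Theorem A.** We know that $A$ is a domain satisfying (F). Let $c(P)=1$. Then $P\neq0$, so $K\otimes_AB=0$. The alternating sum of the ranks in a finite free resolution of ${}_AB$ is therefore zero.

Tensor this resolution with $Q$, which has flat dimension one. We obtain
$$\operatorname{length}_Q\operatorname{Tor}^A_1(Q,B)=\operatorname{length}_Q(Q\otimes_AB)>0.$$
So $\nu(P)=P$ by Lemma 5.1, and Proposition 5.4 applies. ∎

**Proof of Theorem B.** The first assertion follows from Propositions 2.2 and 5.3. If $A$ is Calabi–Yau, then $\omega=A$. Each prime factor $A_i$ of the product then gives a duality pair $(A_i,A_i)$, for which $\nu$ is the identity. Apply Proposition 5.4. ∎

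## 6. The dimension formula

We recall the definitions in [YZ2] for a simple artinian algebra $Q$:

- $\operatorname{H_1tr}Q=\sup\{i:\operatorname{Ext}^i_{Q^e}(Q,Q^e)\ne0\}$.
- $\operatorname{H_2tr}Q=\sup_D\operatorname{injdim}(Q\otimes D)$, where $D$ ranges over division algebras.
- $Q$ is *homologically uniform* if $\operatorname{H_1tr}Q=\operatorname{Htr}Q=\operatorname{H_2tr}Q<\infty$.
- $Q$ is *rigid* if $\operatorname{RHom}_{Q^e}(Q,Q^e)\cong Q^\sigma[-d]$ for an integer $d$ and an automorphism $\sigma$.

One always has $\operatorname{H_1tr}\le\operatorname{Htr}\le\operatorname{H_2tr}$ [YZ2, Lemma 1.2].

**Proof of Theorem C.** Take $\omega=U^{-1}$ and keep the notation $B,Q,W,c$ of Section 3. By Theorem 3.2(b), it suffices to prove two statements:

1. $\operatorname{injdim}(Q\otimes D)\le n-c$ for every simple artinian algebra $D$.
2. $\operatorname{RHom}_{Q^e}(Q,Q^e)\cong Q^\sigma[c-n]$ for some automorphism $\sigma$.

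Put
$$L=\omega\otimes_AQ,\qquad Z=\operatorname{RHom}_A(B,L),\qquad V_j=\operatorname{Tor}^A_j(W,Q).$$
We have $V_j=\operatorname{Tor}^A_j(W,B)\otimes_BQ$, which has finite length as a left $Q$-module by (G3). Also $V_0=W$ is free of rank one on the left. Since $Q$ is semisimple, (7) gives an isomorphism in the derived category of left $Q$-modules
$$Q\otimes_BZ\cong\bigoplus_jV_j[j-c].$$

Each $H^q(Z)$ is a $(B,Q)$-bimodule of finite length over $Q$. By (G3), the cone $T$ of $Z\to Q\otimes_BZ$ has bounded cohomology killed by a nonzero ideal $I$ of $B$.

Let $X$ be any $Q\otimes D$-module. By (G1), $(B/I)\otimes^{\mathrm L}_BX=0$. Change of rings shows that $\operatorname{RHom}_{B\otimes D}(X,-)$ vanishes on all $(B/I)\otimes D$-modules. It therefore vanishes on $T\otimes D$.

Since ${}_AB$ is perfect, $\operatorname{RHom}_{A\otimes D}(B\otimes D,L\otimes D)\cong Z\otimes D$. Consequently
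$$\begin{aligned}\operatorname{RHom}_{A\otimes D}(X,L\otimes D)&\cong\operatorname{RHom}_{B\otimes D}(X,Z\otimes D)\\&\cong\operatorname{RHom}_{B\otimes D}(X,(Q\otimes_BZ)\otimes D)\\&\cong\operatorname{RHom}_{Q\otimes D}(X,(Q\otimes_BZ)\otimes D).\end{aligned}$$
The last step uses flatness of $Q$ over $B$ and the equality $Q\otimes_BX=X$. Taking cohomology gives
$$\operatorname{Ext}^m_{A\otimes D}(X,L\otimes D)\cong\bigoplus_j\operatorname{Ext}^{m+j-c}_{Q\otimes D}(X,V_j\otimes D). \tag{8}$$
By (2), the left side vanishes for $m>n$. The summand $j=0$ proves statement 1.

Now take $D=Q^\circ$ and $X=Q$. The complex $F\otimes_AQ$ is a projective resolution of $Q$ over $A\otimes Q^\circ$. So the left side of (8) is $\operatorname{Ext}^m_{A^e}(A,L\otimes Q)$. By (3),
$$\operatorname{Tor}^A_{n-m}(Q,Q)\cong\bigoplus_j\operatorname{Ext}^{m+j-c}_{Q^e}(Q,V_j\otimes Q). \tag{9}$$
These isomorphisms commute with left multiplication on the last tensor factor $Q$, so (9) is left $Q$-linear.

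Let $s$ be the largest index with $\operatorname{Tor}^A_s(Q,Q)\ne0$. Then $V_s\ne0$. Suppose that $\operatorname{Ext}^i_{Q^e}(Q,Q^e)\ne0$. Since $Q$ is a summand of a finite power of $V_s$, we also have $\operatorname{Ext}^i_{Q^e}(Q,V_s\otimes Q)\ne0$. Taking $m=i-s+c$ in (9) gives $n-m\le s$, that is, $i\ge n-c$. By statement 1, $i=n-c$.

Put $\Theta=\operatorname{Ext}^{n-c}_{Q^e}(Q,Q^e)$, and take $m=n$ in (9). The summands with $j>0$ vanish by statement 1, because $V_j\otimes Q$ is a finitely generated projective $Q^e$-module. Hence $\Theta\cong Q\otimes_AQ=Q$ as a left module. By symmetry, $\Theta$ is also free of rank one on the right.

Choose a left basis element $\theta$, and define an endomorphism $\sigma$ of $Q$ by $\theta q=\sigma(q)\theta$. It is injective because $Q$ is simple. Thus $\theta Q$ has the same right length as $\Theta$, so $\theta Q=\Theta$ and $\sigma$ is onto. This proves statement 2. ∎

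## 7. A regular algebra with zero divisors

**Proof of Theorem D.** Let $A$ have generators $x,y,z,u,v,t$ of degree one and relations
$$\begin{aligned}r_x&=yz-zy+v^2,&r_y&=zx-xz,&r_z&=xy-yx+u^2,\\r_u&=uz+zu+vt,&r_v&=xv+vx+tu,&r_t&=uv.\end{aligned}$$
Then $uv=0$, so $A$ is not a domain.

The relations are the cyclic derivatives of $xyz-yxz+u^2z+xv^2+uvt$. Hence, summing over the six generators $g$, we have in the free algebra
$$w:=\sum_g g\,r_g=\sum_g r_g\,g.$$

Use the degree-lexicographic order with $x>y>u>z>v>t$. The leading words are $yz,\ xz,\ xy,\ uz,\ xv,\ uv$. Their only overlap is $xyz$, and both of its reductions lead to
$$zyx-v^2x-zu^2-vtu.$$
So the relations form a Gröbner basis. Therefore $A$ is Koszul, and its quadratic dual has a basis indexed by the words all of whose subwords of length two are leading words [Pr]. The nonzero graded pieces of the dual thus have dimensions $1,6,6,1$. In particular, the top term of the Koszul complex is generated by $w$.

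Let $\mathbf x$ be the column of generators, and write $w=\mathbf x^{T}M\mathbf x$ with $M$ a matrix of linear forms. Both $M\mathbf x$ and $\mathbf x^TM$ list the relations. The Koszul resolution of the left module $k$ is
$$0\to A\xrightarrow{\ \cdot\,\mathbf x^T\ }A^6\xrightarrow{\ \cdot\,M\ }A^6\xrightarrow{\ \cdot\,\mathbf x\ }A .$$
Its $A$-dual is the Koszul resolution of the right module $k$, up to shift, and conversely. Hence $A$ is AS regular of dimension three. ∎
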